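\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand\sO{{\mathcal O}}
\newcommand\sA{{\mathcal A}}
\newcommand\sB{{\mathcal B}}
\newcommand\sU{{\mathcal U}}
\newcommand\sF{{\mathcal F}}
\newcommand\sE{{\mathcal E}}
\newcommand\sI{{\mathcal I}}
\newcommand\CC{{\mathbb C}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\DD{{\mathbb D}}
\newcommand\db{\bar\partial}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}

\title[The flat summand of relative pluricanonical direct images]
{The flat summand in the decomposition theorem for relative pluricanonical bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

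\begin{document}

\begin{abstract}
Lombardi and Schnell showed that, for a surjective morphism $f\colon X\to Y$ of smooth projective varieties and $m\geq 2$, the sheaf $f_*\omega_{X/Y}^{\otimes m}$ is the direct sum of a hermitian flat bundle and a generically ample sheaf. We determine the two summands. The flat one vanishes for every $m\geq 2$, unless $f$ becomes birational to a product after a finite \'etale base change. In that case all the direct images are flat with finite monodromy. No hypothesis is made on the fibers, and the proof does not use abundance. We also prove versions for klt pairs and for pseudo-effective twists with trivial multiplier ideal.
\end{abstract}

\maketitle

\section{Introduction}

Consider a surjective morphism $f\colon X\to Y$ of smooth complex projective varieties, with $\dim Y>0$. Building on work of Fujita, Catanese--Kawamata \cite{CK} and Iwai \cite{Iw}, Lombardi and Schnell \cite[Theorem 2]{LS} obtained for each $m\geq 2$ a decomposition
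\begin{equation}\label{eq:ls}
f_*\omega_{X/Y}^{\otimes m}\;\simeq\;\sU_m\oplus\sA_m .
\end{equation}
Here $\sU_m$ is a hermitian flat bundle, and $\sA_m$ is zero or \emph{generically ample}, that is, ample on a general complete intersection curve of large degree. The purpose of this paper is to say exactly when each summand occurs. The answer involves the following notion.

\begin{defn}
The morphism $f$ is \emph{\'etale-split} if there are a connected finite \'etale cover $Y'\to Y$ and a smooth projective $F$, possibly disconnected, such that $X\times_YY'$ is birational to $F\times Y'$ over $Y'$.
\end{defn}

\begin{theorem}\label{thm:main}
Let $f\colon X\to Y$ be a surjective morphism of smooth projective varieties such that $f_*\omega_{X/Y}^{\otimes m}\neq 0$ for some $m\geq 1$. The following are equivalent.
\begin{enumerate}
\item[(a)] The flat summand $\sU_m$ is nonzero for some $m\geq 2$.
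\item[(b)] For every $m\geq 1$ the sheaf $f_*\omega_{X/Y}^{\otimes m}$ is hermitian flat with finite monodromy.
\item[(c)] The morphism $f$ is \'etale-split.
\end{enumerate}
In particular, if $f$ is not \'etale-split, then $f_*\omega_{X/Y}^{\otimes m}$ is generically ample or zero for every $m\geq2$.
\end{theorem}

For instance, over a simply connected base a flat summand occurs only if $X$ is birational to a product over $Y$.

The alternative between flatness and generic ampleness is proved in \cite[Theorem 4]{LS} when $f$ is smooth, with relatively semi-ample canonical bundle, outside a subset of codimension two in $Y$. Over curves, versions of it are due to Viehweg--Zuo \cite[Proposition 2.7]{VZ} and Fu--Xiao \cite{FX}; see also \cite[Theorem 3.4]{CP1}. The main point of Theorem \ref{thm:main} is the geometric conclusion (c). When the general fiber has a good minimal model, Kawamata \cite{Ka} showed that a fibration whose direct images all have degree zero is birationally isotrivial. The existence of good minimal models has recently been announced in \cite{O1,HJL}, and the variation of the whole fiber is studied in \cite{O2}; we use none of these results. For certain fibers with trivial canonical bundle an \'etale splitting over curves appears in \cite{Zh}. Local triviality of log Calabi--Yau families with flat direct image is proved in \cite{CGP}.

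We deduce Theorem \ref{thm:main} from a twisted statement. A \emph{klt twist} on $X$ is a $\QQ$-divisor $L$ with a singular hermitian metric $e^{-\lambda}$ of semi-positive curvature such that $e^{-\lambda}$ is locally integrable. The metric need not have analytic singularities. Given a fibration $f\colon X\to Y$ (a surjective morphism with connected fibers), we put
$$D=K_{X/Y}+L,\qquad \sF_m=f_*\sO_X(mD),\qquad J=\{\,m\geq 2\mid mL\text{ is integral and }\sF_m\neq0\,\}.$$
For $m\in J$ the sheaf $\sF_m$ again decomposes as in \eqref{eq:ls}; see Lemma \ref{lem:dec}.

\begin{theorem}\label{thm:twisted}
Let $f\colon X\to Y$ be a fibration of smooth projective varieties and let $L$ be a klt twist. Suppose that $\sF_m$ has a nonzero hermitian flat summand for some $m\in J$.
\begin{enumerate}
\item[(i)] The sheaf $\sF_k$ is hermitian flat for every $k\in J$.
\item[(ii)] The fibration $f$ is birationally isotrivial. More precisely, there are a finite \'etale cover $Y'\to Y$, a normal projective variety $F$ and a connected linear algebraic group $G\subset\Aut(F)$ such that the generic fiber of $X\times_YY'\to Y'$ is birational to the twist of $F$ by a $G$-torsor over $\CC(Y')$.
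\item[(iii)] If the general fiber is not uniruled, or if $Y$ is a curve, then $f$ is \'etale-split.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If (c) holds, then every $f_*\omega_{X/Y}^{\otimes m}$ becomes trivial on $Y'$, by flat base change and birational invariance. This gives (b), and (b) clearly implies (a).

Assume (a), and let $X\xrightarrow{f'}Z\xrightarrow{\pi}Y$ be the Stein factorization. Over a general complete intersection curve $C$ we have, by \cite[Corollary 18]{LS} and its proof,
$$f_*\omega_{X/Y}^{\otimes m}|_C\simeq\pi_*(\omega_{Z_C/C}\otimes\sE),\qquad \sE=f'_*\omega_{X_C/Z_C}^{\otimes m}\otimes\omega_{Z_C/C}^{\otimes (m-1)} .$$
By duality, the projection to $\sU_m|_C$ gives a nonzero map $\sE\to\pi^*(\sU_m|_C)$, so $\sE$ is not ample. The first factor of $\sE$ is nef by \eqref{eq:ls}, hence $Z_C\to C$ is unramified. By purity of the branch locus $\pi$ is \'etale.

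Duality now gives a nonzero map $f'_*\omega_{X/Z}^{\otimes m}\to\pi^*\sU_m$, so its source has a nonzero flat summand. The general fiber of $f'$ has a nonzero plurigenus and is not uniruled. By Theorem \ref{thm:twisted} with $L=0$, a finite \'etale cover $Z'\to Z$ splits $f'$. The Galois closure of $Z'\to Y$ then splits $f$.
\end{proof}

For pairs, the restriction in (iii) is unnecessary.

\begin{theorem}\label{thm:klt}
Let $f\colon X\to Y$ be a fibration of smooth projective varieties and let $L=\Delta$ be an effective $\QQ$-divisor with $(X,\Delta)$ klt. Then either $\sF_m$ is generically ample for all $m\in J$, or $f$ is \'etale-split and $\sF_m$ is hermitian flat with finite monodromy for all $m\in J$.
\end{theorem}

Here is the idea of the proof. Over a curve, a flat summand defines a cohomology class whose harmonic representative yields a rational vector field transverse to the fibers. In \S\ref{sec:field} we show that, for $m\geq 2$, its poles are confined to divisors along which a given semi-positive metric on $D$ has positive Lelong number. In \S\ref{sec:bergman} we provide a metric for which the horizontal divisors of this kind are contracted on a model given by \cite{BCHM}. The flow then trivializes that model.

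That harmonic forms in a semi-positive bundle give holomorphic ones goes back to Enoki, Takegoshi and \cite{DPS}. Vector fields are extracted from flat direct images in \cite{Be1,CGP}, and we claim no priority for the general plan of regularizing such a field on a birational model (compare \cite{O2}).

\section{Bergman weights}\label{sec:bergman}

A \emph{weight} on a $\QQ$-divisor is the collection $\phi$ of local functions describing a singular metric $e^{-\phi}$. Plurisubharmonic (psh) weights are understood not to be identically $-\infty$, and bounds on weights refer to a fixed smooth weight. If $\phi$ is a weight on $D$, then $e^{\phi-\lambda}$ is a measure on each smooth fiber.

For a psh weight $\phi$ and a prime divisor $E=\{z=0\}$, let $\nu_E(\phi)$ be the largest $\nu$ with $\phi\leq\nu\log|z|^2+O(1)$. By Siu's theorem, $\phi-\nu_E(\phi)\log|z|^2$ is psh, and $\nu_E(\phi)$ is the Lelong number at a very general point of $E$. If $\nu_E(\phi)=0$, then by Skoda's theorem each $e^{-c\phi}$ with $c>0$ is integrable near such a point. Finally, the openness theorem \cite{Be2} says that $e^{-\lambda}\in L^{1+\epsilon}_{\rm loc}$ for some $\epsilon>0$. By H\"older's inequality, for every psh weight $\phi$,
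\begin{equation}\label{eq:open}
e^{-\delta\phi-\lambda}\ \text{ is locally integrable for all small }\delta>0 .
\end{equation}

We use the following theorem of Berndtsson and P\u aun \cite{BP}; see \cite[Theorem 4.2.2]{PT}.

\begin{theorem}\label{thm:bp}
Let $f\colon X\to Y$ be a fibration, $L$ a klt twist and $k\in J$. The weight given on almost every fiber $X_y$ by
$$\sup\Big\{\tfrac1k\log|s|^2\;\Big|\;s\in H^0(X_y,kD),\ \int_{X_y}|s|^{2/k}e^{-\lambda}=1\Big\}$$
agrees almost everywhere with a psh weight on $D$ defined on all of $X$.
\end{theorem}

\begin{lemma}\label{lem:dec}
For $m\in J$ we have $\sF_m\simeq\sU_m\oplus\sA_m$, with $\sU_m$ hermitian flat and $\sA_m$ generically ample or zero.
\end{lemma}

\begin{proof}
Let $\phi$ be the weight of Theorem \ref{thm:bp} for $k=m$, and give $M=(m-1)D+L$ the weight $\varphi=(m-1)\phi+\lambda$. On almost every fiber all sections of $mD$ are $L^2$ for $\varphi$. By the Ohsawa--Takegoshi theorem, $f_*(\omega_{X/Y}\otimes M\otimes\sI(\varphi))\subset\sF_m$ is therefore a subsheaf of full rank. It has a semi-positive metric with the minimal extension property \cite[Theorem 21.1]{HPS}. Hence so does $\sF_m$ \cite[Proposition 6]{LS}, and such sheaves decompose as stated \cite[Theorem 3]{LS}.
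\end{proof}

For the rest of this section the base is a point, so that $D=K_X+L$. Let $A$ be an ample divisor with a smooth weight $a$ of positive curvature. Take positive rationals $\epsilon_i\to0$ and integers $k_i\to\infty$, with $k_iL$ and $k_i\epsilon_i$ integral, such that $V_i=H^0(X,k_i(D+\epsilon_iA))\neq0$. For $s\in V_i$ put $\tau_s=k_i^{-1}\log|s|^2-\epsilon_ia$. Call $s$ \emph{normalized} if $\int_Xe^{\tau_s-\lambda}=1$, and set
\begin{equation}\label{eq:phii}
\phi_i=\sup\{\tau_s\mid s\in V_i\text{ normalized}\}.
\end{equation}
Then $\phi_i+\epsilon_ia$ is psh. The mean value inequality for $|s|^{2/k_i}$ bounds the $\phi_i$ uniformly from above. Their limits are variants of Tsuji's supercanonical metrics \cite{Ts}.

The next result is a form of the theorem on Lelong numbers of minimal metrics on adjoint bundles, due to OpenAI \cite{O3} and developed further in \cite{CP2,Kdlt}. We do not claim it as new, and the idea of cutting off an extremal section comes from \cite{O3}. We give a full proof in the form we need.

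\begin{prop}\label{prop:lelong}
Suppose that $\phi_i$ converges almost everywhere to a psh weight $\phi$ on $D$. If a prime divisor $E$ lies in the base locus of no $V_i$, then $\nu_E(\phi)=0$.
\end{prop}

\begin{proof}
For $p\geq1$ consider the assertion
\begin{equation}\tag{$*_p$}
\int_Xe^{p\tau_s-(p-1)\phi-\lambda}\ \text{ is bounded uniformly for large $i$ and normalized }s\in V_i .
\end{equation}
Applied to a section not vanishing on $E$, it gives $(p-1)\nu_E(\phi)<1$. Since $(*_1)$ is trivial, it suffices to show that $(*_p)$ implies $(*_q)$ for $q=3p/2$. Assume that $(*_p)$ holds and $(*_q)$ fails, and pass to a subsequence witnessing the failure. Constants below do not depend on $i$.

\emph{Step 1: an extremal section.} For constants $c_i\geq0$ put $\tilde\phi=\max(\phi,\phi_i-c_i)$ and
$$\mu=e^{\tilde\phi-\lambda},\qquad w_s=\tau_s-\tilde\phi,\qquad I_r(s)=\int_Xe^{rw_s}\,d\mu\qquad(r=p,q).$$
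The masses $\mu(X)$ are bounded. For normalized $s$ we have $w_s\leq c_i$, so $I_r$ is finite and continuous on $V_i$. Also, on normalized sections $I_p$ lies between two positive constants, by H\"older's inequality and $(*_p)$. By monotone convergence we can choose the $c_i$ so that the maximum of $I_q$ on normalized sections tends to infinity.

Let $s$ be a normalized section maximizing the scale-invariant ratio $I_q^{1/q}/I_p^{1/p}$. Then $I_q(s)\to\infty$. Write $w=w_s$, and consider the probability measures $\mu_r=e^{rw}\mu/I_r(s)$. By dominated convergence,
$$\eta_i:=\int_{\{w\geq1\}}e^{w}\,d\mu\;\leq\;\int_{\{\phi_i-\phi\geq1\}}e^{\phi_i-\lambda}\longrightarrow0 .$$
As $\int e^wd\mu=1$, H\"older's inequality gives $\mu_p\{w<1\}\geq c>0$ for large $i$. On the other hand $\mu_q\{w\leq2\}\to0$. Fix a smooth $\chi\colon\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Then
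\begin{equation}\label{eq:gap}
\int\chi(w)\,d\mu_p\leq1-c,\qquad\int\chi(w)\,d\mu_q\longrightarrow1 .
\end{equation}

\emph{Step 2: cutting it off.} Let $\gamma(t)=2pt-\frac p2\log(1+e^t)$, so that $1<\gamma'<2p$ and $\gamma''<0$. The weights $x=\tau_s+\epsilon_ia$ and $y=\tilde\phi+\epsilon_ia$ are psh, and $w=x-y$. On $k_i(D+\epsilon_iA)-K_X$ take the weight
$$\Psi=k_ix-y-\gamma(x-y)+\epsilon_ia+\lambda,\qquad\text{so that}\quad |s|^2e^{-\Psi}=e^{\gamma(w)}\mu .$$
For $k_i\geq2p$ the function $k_ix-y-\gamma(x-y)$ is convex and increasing in both variables. Thus $\Psi$ is psh, and $i\partial\db\Psi\geq|\gamma''(w)|\,i\partial w\wedge\db w$ when the weights are smooth. H\"ormander's estimate \cite[Th\'eor\`eme 4.1]{De} for the form $\db(\chi(w)s)$ gives $S\in V_i$ such that $g=S/s$ satisfies
\begin{equation}\label{eq:horm}
\int|g-\chi(w)|^2e^{\gamma(w)}d\mu\;\leq\;c'\int_{\{w\geq1\}}e^{\tau_s-\lambda}=c'\eta_i,
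\qquad c'=\max_{t\in[1,2]}\frac{\chi'(t)^2e^{\gamma(t)-t}}{|\gamma''(t)|}.
\end{equation}

To justify this for singular weights, work on an affine open set where $s$ has no zeros and the bundles are trivial. Replace $y$ and $\lambda$ by decreasing sequences of smooth psh functions \cite[Theorem 5.5]{FN}. This lowers $w$ and $e^{-\lambda}$, so the bound $c'\eta_i$ is preserved. The approximating weights decrease to $\Psi$, and Montel's theorem and Fatou's lemma give $S$ on the affine set. It extends to $X$ because $\Psi$ is bounded above.

For $r=p,q$ the function $e^{2rw-\gamma(w)}$ is at most a constant times $1+e^{rw}$. Hence \eqref{eq:horm} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:close}
\int|g-\chi(w)|\,d\mu_r\longrightarrow0\qquad(r=p,q).
\end{equation}

\emph{Step 3: the first variation.} For $z\in\CC$ we have $I_r(s+zS)=I_r(s)\int|1+zg|^{2r/k_i}d\mu_r$. If $k_i\geq2q$, then $\big||1+zg|^{2r/k_i}-1\big|\leq|zg|$. Dominated convergence yields
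$$\tfrac1r\log I_r(s+zS)=\tfrac1r\log I_r(s)+\tfrac2{k_i}\operatorname{Re}\Big(z\int g\,d\mu_r\Big)+o(|z|).$$
The maximality of $s$ forces $\int g\,d\mu_p=\int g\,d\mu_q$. This contradicts \eqref{eq:gap} and \eqref{eq:close}.
\end{proof}

\section{The vector field of a flat summand}\label{sec:field}

In this section $f\colon X\to C$ is a fibration over a smooth projective curve, $n=\dim X$, and $L$ is a klt twist. We fix $m\in J$ and a hermitian flat summand $\sU\neq0$ of $\sF_m$. Its inclusion is a section
$$\sigma\in H^0\big(X,\sO_X(mD)\otimes f^*\sU^\vee\big),$$
and $\frac1m\log|\sigma|^2$ is a psh weight on $D$.

\begin{prop}\label{prop:field}
In this situation the following hold.
\begin{enumerate}
\item[(a)] For a fiber $X_t$ and $\epsilon>0$, the divisor $D-\epsilon X_t$ is not pseudo-effective.
\item[(b)] Let $\phi$ be any psh weight on $D$. There is a rational section $v$ of $T_X\otimes f^*\omega_C$, with $df(v)\neq0$, that has no pole along any prime divisor $E$ with $\nu_E(\phi)=0$.
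\item[(c)] Write $v=v_0\otimes dt$ in a local coordinate on $C$. For every test function $g$ supported where $v$ is regular,
$$\int v_0(g)\,|\sigma|^{2/m}e^{-\lambda}\wedge i\,dt\wedge d\bar t=0 .$$
\end{enumerate}
\end{prop}

\begin{proof}
Put $M=(m-1)D+L$, so that $K_X+M=mD+f^*K_C$. Fix K\"ahler forms $\rho$ on $X$ and $\omega$ on $C$. Then $\xi=\sigma\wedge f^*\omega$ is a $\db$-closed $(n,1)$-form with values in $M\otimes f^*\sU^\vee$. It is not exact. Indeed, its class comes from the Leray injection
$$H^1(C,\omega_C\otimes\sF_m\otimes\sU^\vee)\hookrightarrow H^1(X,\omega_X\otimes M\otimes f^*\sU^\vee),$$
and the projection $\sF_m\to\sU$ followed by the trace sends it to ${\rm rk}(\sU)[\omega]\neq0$.

Suppose (a) fails. Then $D$ has a weight $\phi'$ whose curvature dominates a positive multiple of $f^*\omega$. So does the curvature of the weight
$$\tfrac{m-1-\delta}{m}\log|\sigma|^2+\delta\phi'+\lambda$$
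on $M$. For small $\delta>0$ the section $\sigma$ is $L^2$ for this weight, by \eqref{eq:open}. The only antiholomorphic differential in $\xi$ is $d\bar t$, so $\xi$ has finite norm with respect to the curvature. Then $\xi$ is exact by \cite[Th\'eor\`eme 5.1]{De}, a contradiction. We prove (b) and (c) in four steps.

\emph{Step 1: the harmonic representative.} Set
$$\psi=\tfrac1m\log\big(|\sigma|^2+e^{m\phi}\big),\qquad\varphi=(m-1)\psi+\lambda,\qquad q=|\sigma|^2e^{-m\psi}\in[0,1].$$
We use the $L^2$ norms given by $\rho$, the weight $\varphi$ on $M$ and the flat metric of $\sU$. The form $\xi$ is $L^2$ because $|\sigma|^2e^{-\varphi}=qe^{\psi-\lambda}$.

Let $\sB$ be the closure of the space of forms $\db\beta$, where $\beta$ is an $(n,0)$-form and both $\beta$ and $\db\beta$ are $L^2$. Let $\theta$ be the orthogonal projection of $\xi$ to $\sB^\perp$; it is $\db$-closed. Our norm dominates the norm of a smooth metric, for which $\db$ has closed range. Hence all elements of $\sB$ are exact, and $\theta\neq0$.

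We use the K\"ahler metric to turn an $(n,1)$-form $\alpha$ into a vector field $\alpha^\sharp$ with values in $\omega_X\otimes M\otimes f^*\sU^\vee$. Its components in a local flat unitary frame of $\sU^\vee$ are denoted $\alpha^\sharp_\kappa$.

\emph{Step 2: $\theta^\sharp$ is holomorphic.} Let $U\subset X$ be an affine open set on which $K_{X/C}$ and $L$ are trivial and $\sigma$ has no zeros. On $U$ write $\phi$ and $\lambda$ as decreasing limits of smooth psh functions $\phi^j$ and $\lambda^j$, and define $\psi_j,\varphi_j,q_j$ accordingly. Exhaust $U$ by sublevel sets $U_j\Subset U$ of a strictly psh exhaustion. Choose complete K\"ahler metrics $\rho_j\geq\rho$ on $U_j$ with $\rho_j=\rho$ on $U_{j-1}$. The norms $\|\cdot\|_j$ given by $(U_j,\rho_j,\varphi_j)$ are at most $\|\cdot\|$ on forms of type $(n,0)$ and $(n,1)$.

Let $\beta_j$ minimize $\|\beta\|_j^2+\|\theta-\db\beta\|_j^2$, and put $\alpha_j=\theta-\db\beta_j$. Then
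$$\db\alpha_j=0,\qquad\db^*_j\alpha_j=\beta_j,\qquad\|\alpha_j\|_j^2+\|\beta_j\|_j^2\leq\|\theta\|^2 .$$
A subsequence converges weakly on compact subsets of $U$ to forms $\alpha_\infty,\beta_\infty$ with $\|\alpha_\infty\|^2+\|\beta_\infty\|^2\leq\|\theta\|^2$ and $\alpha_\infty=\theta-\db\beta_\infty$. This equation between $L^2$ forms extends across $X\smallsetminus U$ \cite[Lemme 6.9]{De}. Since $\theta\perp\sB$, we get $\|\alpha_\infty\|\geq\|\theta\|$, so $\beta_\infty=0$ and $\alpha_\infty=\theta$. Therefore $\liminf\|\alpha_j\|_j\geq\|\theta\|$, and $\|\beta_j\|_j\to0$.

The Bochner--Kodaira inequality on the complete manifold $U_j$ now reads
\begin{equation}\label{eq:bk}
\|\db\alpha_j^\sharp\|_j^2+\sum_\kappa\int_{U_j}\partial\db\varphi_j\big(\alpha^\sharp_{j,\kappa},\overline{\alpha^\sharp_{j,\kappa}}\big)\,e^{-\varphi_j}\;\leq\;\|\beta_j\|_j^2\longrightarrow0 .
\end{equation}
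Thus $\theta^\sharp$ is holomorphic on $U$. Being $L^2$, it is holomorphic on $X$.

\emph{Step 3: changing the weight.} Let $\Pi$ be the orthogonal projection of $f^*\sU^\vee$ onto the line determined by $\sigma$. Put $Q=q\Pi$ and $Q_j=q_j\Pi$. We claim that
\begin{equation}\label{eq:orth}
\langle R(Q)\eta,\theta\rangle=0\quad\text{for all }\eta\in\sB\text{ and all bounded Borel functions }R\text{ on }[0,1].
\end{equation}
By the spectral theorem and continuity, it is enough to treat $R(Q)=Q^l$ and $\eta=\db\beta$.

With $x=\log|\sigma|^2$ and $u=x-m\phi^j$, a direct computation gives
\begin{align*}
\db Q_j&=q_j\,\db\Pi+q_j(1-q_j)\,\db u\cdot\Pi,\\
m\,i\partial\db\psi_j&\geq q_j\,i\partial\db x+q_j(1-q_j)\,i\partial u\wedge\db u .
\end{align*}
Moreover $|\db\Pi(\bar\zeta)|^2=\partial\db x(\zeta,\bar\zeta)$ for every tangent vector $\zeta$ of type $(1,0)$. Since $m\geq2$, it follows that
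\begin{equation}\label{eq:dq}
|\db Q_j(\bar\zeta)|^2\leq2m\,\partial\db\psi_j(\zeta,\bar\zeta)\leq4\,\partial\db\varphi_j(\zeta,\bar\zeta).
\end{equation}
As $Q_j$ is smooth near the closure of $U_j$, we may write
$$\langle Q_j^l\,\db\beta,\alpha_j\rangle_j=\langle Q_j^l\beta,\beta_j\rangle_j-\langle\db(Q_j^l)\wedge\beta,\alpha_j\rangle_j .$$
By \eqref{eq:bk}, \eqref{eq:dq} and Cauchy--Schwarz, both terms on the right are $O(\|\beta\|\,\|\beta_j\|_j)$ and tend to zero.

The left side tends to $\langle Q^l\db\beta,\theta\rangle$. Indeed, on a compact set $K\subset U$ the forms $e^{-\varphi_j/2}Q_j^l\db\beta$ converge in $L^2$ by dominated convergence, while $e^{-\varphi_j/2}\alpha_j$ converges weakly to $e^{-\varphi/2}\theta$. The contribution of $U_j\smallsetminus K$ is at most $\|\theta\|$ times the norm of $\db\beta$ on $U\smallsetminus K$. This proves \eqref{eq:orth}.

\emph{Step 4: conclusion.} Take $\eta=\xi-\theta$ in \eqref{eq:orth}. For bounded $R\geq0$, Cauchy--Schwarz gives
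\begin{equation}\label{eq:key}
\langle R(Q)\theta,\theta\rangle\leq\langle R(Q)\xi,\xi\rangle .
\end{equation}
By monotone convergence this holds for all Borel functions $R\geq0$.

First let $R$ be the indicator function of $\{0\}$. Then $R(Q)=1-\Pi$ kills $\xi$, hence also $\theta$. So $\theta^\sharp=v\otimes\sigma$ for a rational section $v$ of $T_X\otimes f^*\omega_C$. The integrand of $\langle\xi,\theta\rangle=\|\theta\|^2\neq0$ is a multiple of $\overline{df(v)}$, and therefore $df(v)\neq0$.

Next take $R(q)=q^{-1-\delta}$ for $q>0$, and $R(0)=0$. Then
$$R(q)|\sigma|^2e^{-\varphi}=|\sigma|^{-2\delta}e^{b\psi-\lambda},\qquad b=1+m\delta .$$
For small $\delta>0$ the right side of \eqref{eq:key} is finite by \eqref{eq:open}. Since $\psi\geq\phi$, the function $|v|^2|\sigma|^{-2\delta}e^{b\phi}$ is locally integrable.

Suppose $v$ has a pole along $E=\{z=0\}$. Then $\sigma$ vanishes on $E$, because $v\otimes\sigma$ is holomorphic. Thus $|z|^{-2-2\delta}e^{b\phi}$ is integrable near a general point of $E$. If $\nu_E(\phi)$ were zero, then near a very general point of $E$ we would get
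$$\int|z|^{-2}\leq\Big(\int|z|^{-2-2\delta}e^{b\phi}\Big)^{\frac1{1+\delta}}\Big(\int e^{-b\phi/\delta}\Big)^{\frac\delta{1+\delta}}<\infty,$$
which is absurd. This proves (b).

For (c), apply \eqref{eq:orth} to $\eta=\db(\bar g\,\sigma\wedge dt)$ and to truncations of $R(q)=q^{1/m-1}$. Since $q^{1/m-1}|\sigma|^2e^{-\varphi}=|\sigma|^{2/m}e^{-\lambda}$ is integrable, dominated convergence gives the identity.
\end{proof}

\section{Proof of Theorem \ref{thm:twisted}}\label{sec:proof}

Let $\sU\neq0$ be a hermitian flat summand of $\sF_m$, and let $A$ be an ample divisor on $X$.

\subsection{A birational model}
For rational $\epsilon>0$, let $\mathbf B_\epsilon\subset X$ be the stable base locus of $D+\epsilon A$ relative to $Y$. These sets grow as $\epsilon$ decreases, and all lie in the relative base locus of $mD$. Hence the union $N$ of the prime divisors contained in $\mathbf B_\epsilon$ is the same for all small $\epsilon$. Fix one such value $\epsilon_0$.

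For large divisible $k$, the Ohsawa--Takegoshi theorem shows that a basis $(s_j)$ of $H^0(X,k(L+\epsilon_0A))$ satisfies $\frac1k\log\sum|s_j|^2\geq\lambda-O(1)$. So a general member of this linear system, divided by $k$, is a klt boundary $\Delta_0\sim_\QQ L+\epsilon_0A$. The divisor $K_X+\Delta_0$ is big over $Y$, so by \cite[Theorem 1.2]{BCHM} it has a log canonical model $W$ over $Y$. The map $X\dashrightarrow W$ is a birational contraction, and it contracts $N$. Thus some open set $W^\circ\subset W$, with complement of codimension at least two, is identified with an open subset of $X\smallsetminus N$.

Choose a dense open set $Y^0\subset Y$ over which $f$ is smooth, $W$ is flat with normal irreducible fibers, and $W_y\smallsetminus W^\circ$ has codimension at least two in $W_y$.

Call a smooth complete intersection curve $C\subset Y$ \emph{good} if it meets $Y^0$ and the following hold:
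\begin{itemize}
\item $X_C=f^{-1}(C)$ is smooth and meets every component of every $\mathbf B_\epsilon$ properly;
\item $e^{-\lambda}$ is locally integrable on $X_C$;
\item $\sF_k|_C\simeq f_*\sO_{X_C}(kD)$ for all $k\in J$.
\end{itemize}
For any very ample divisor, almost every complete intersection curve is good. This follows from the theorems of Bertini and Fubini and from the proof of \cite[Lemma 17]{LS}, which applies to any line bundle. If $\dim Y=1$ we take $C=Y$. Proposition \ref{prop:field} applies to $X_C\to C$ for every good curve.

\subsection{Proof of (i)}
Suppose that $\sA_k\neq0$ in Lemma \ref{lem:dec}, and choose a good curve on which $\sA_k$ is ample. For $t\in C$ and large $j$, the bundle $\operatorname{Sym}^j(\sA_k|_C)\otimes\sO_C(-t)$ is globally generated. It maps nontrivially to $f_*\sO_{X_C}(jkD-X_t)$. So $jkD|_{X_C}-X_t$ is linearly equivalent to an effective divisor, contrary to Proposition \ref{prop:field}(a).

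\subsection{The model over a good curve}

\begin{lemma}\label{lem:curve}
Let $C$ be a good curve. The fibers of $W$ over some cofinite set $C^0\subset C\cap Y^0$ are all isomorphic to one variety $F$. Moreover, every point $0\in C$ is the center of a disc $\DD$ with a holomorphic trivialization
$$\Phi\colon F\times\DD^*\longrightarrow W|_{\DD^*}$$
such that $\Phi(x,\cdot)$ extends to a holomorphic map $\DD\to W$ for all $x$ in a nonempty Euclidean open set $\Omega\subset F$.
\end{lemma}

\begin{proof}
Choose $\epsilon_i\to0$ and sufficiently divisible $k_i\to\infty$ such that the relative base locus of $k_i(D+\epsilon_iA)$ is $\mathbf B_{\epsilon_i}$. Define $\phi_i$ on $X_C$ fiber by fiber, using \eqref{eq:phii}. By Theorem \ref{thm:bp} for the twist $L+\epsilon_iA$, the weight $\phi_i+\epsilon_ia$ agrees almost everywhere with a psh weight.

Over a small disc of regular values the $\phi_i$ are uniformly bounded above, by the mean value inequality. Their suprema on $X_C$ are bounded below, because $\int_{X_t}e^{\phi_i-\lambda}\geq1$ for almost all $t$ and $e^{-\lambda}$ is integrable. By compactness of quasi-psh functions, a subsequence converges almost everywhere to a psh weight $\phi$ on $D|_{X_C}$.

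Let $E\not\subset N$ be a prime divisor of $X_C$ dominating $C$. It lies in no $\mathbf B_{\epsilon_i}$. For almost every $t$, Proposition \ref{prop:lelong} applies on $X_t$ to the components of $E\cap X_t$. Lelong numbers do not decrease under restriction, so $\nu_E(\phi)=0$. In addition, every fiber $X_t$ has a component $E$ with $\nu_E(\phi)=0$. Otherwise $D-\epsilon X_t$ would be pseudo-effective on $X_C$ for some $\epsilon>0$, contrary to Proposition \ref{prop:field}(a).

Let $v$ be given by Proposition \ref{prop:field}(b) for this $\phi$. Its poles lie in $N$ and in finitely many fibers. So over a cofinite set $C^0$ it is regular on $W^\circ|_{C^0}$, and hence on the normal variety $W|_{C^0}$. The function $df(v)$ is then constant on the fibers and comes from $C$. It has no poles, since $v$ is regular along a component of every fiber. After scaling, $df(v)=1$. Vector fields on complex spaces have local flows \cite{Kau}, and $W$ is proper over $Y$. Thus the flow of $v$ trivializes $W|_{C^0}$ locally over $C^0$.

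Finally let $0\in C$, and let $E$ be a component of $X_0$ along which $v=v_0\otimes dt$ is regular. Since $v_0(t)=1$, the integral curves through a small open subset of $E$ are sections of $X_C$ over a disc $\DD$, and they fill an open subset of $X_C$. Those meeting $W^\circ$ define holomorphic sections $\DD\to W$, which are integral curves over $\DD^*\subset C^0$. The monodromy of the flow around $0$ therefore fixes a nonempty open subset $\Omega$ of the irreducible variety $F$. So it is the identity, and the flow gives $\Phi$.
\end{proof}

We also need a standard fact on torsors.

\begin{lemma}\label{lem:torsor}
Let $\bar H$ be a complex algebraic group whose identity component $B$ is an abelian variety. Every $\bar H$-torsor over a field $K\supset\CC$ is induced from a Galois extension of $K$ whose group is a finite subgroup of $\bar H(\CC)$.
\end{lemma}

\begin{proof}
Let $T$ be the torsion subgroup of $B(\CC)$, which is also that of $B(\bar K)$. Both $B(\CC)/T$ and $B(\bar K)/T$ are $\QQ$-vector spaces. Hence $\bar H(\CC)/T\to\bar H/B$ has a homomorphic section $\varsigma$. Modulo $T$, a Galois cocycle $c$ defining the torsor has the form $b\cdot\varsigma(\bar c)$, where $\bar c$ is its image in $\bar H/B$ and $b$ is a cocycle in a twist of $B(\bar K)/T$. Such a $b$ is a coboundary. We may therefore assume that $c$ takes values in $\bar H(\CC)$. It is then a continuous homomorphism and has finite image.
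\end{proof}

\subsection{Proof of (ii) and (iii)}
The pairs $(y,y')\in Y^0\times Y^0$ with $W_y\simeq W_{y'}$ form the image of an $\Isom$ scheme, which is a countable union of constructible sets. By Lemma \ref{lem:curve} this union contains $C^0\times C^0$ for every good curve, so one of the sets is dense. After shrinking $Y^0$, all fibers are thus isomorphic to one variety $F$, and $\Isom_{Y^0}(F\times Y^0,W)$ is an $\Aut(F)$-torsor, trivial on a finite cover of $Y^0$.

A cocycle defining it meets only finitely many components of $\Aut(F)$. So it contains, as an open and closed subscheme, a torsor $P$ under an open subgroup $H\subset\Aut(F)$ of finite type. By Chevalley's theorem there is a connected normal linear subgroup $G\subset H$ such that the identity component of $\bar H=H/G$ is an abelian variety.

Apply Lemma \ref{lem:torsor} and shrink $Y^0$ again. We obtain a finite Galois cover $Y'\to Y$, with $Y'$ normal and with group $\Gamma\subset\bar H$, such that $P/G$ is induced from the \'etale cover $Y'|_{Y^0}$. Equivalently, there is an $H$-equivariant morphism
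$$\alpha\colon P\times_YY'\to\bar H\qquad\text{with}\qquad\alpha(p,y'g)=g^{-1}\alpha(p,y')\quad(g\in\Gamma).$$
The fiber $\alpha^{-1}(1)$ is a reduction of $P$ to $G$ over $\CC(Y')$. It remains to show that $Y'\to Y$ is \'etale.

If not, it is branched along a divisor, by purity. Take a good curve $C$ meeting this divisor transversally at a general point $0$. The local monodromy of the cover over $\DD^*$ is an element $g\neq1$ of $\Gamma$, acting by a rotation on a disc $\DD'\subset Y'$ above $\DD$. After composing with an automorphism of $F$, the map $\Phi$ of Lemma \ref{lem:curve} is a holomorphic section of $P$ over $\DD^*$.

This section is meromorphic at $0$. Indeed, $\Omega$ is Zariski dense, so it contains points $x_1,\dots,x_r$ with trivial common stabilizer in $H$. Evaluation at these points embeds $P$ as a locally closed subvariety of the $r$-fold fiber power of $W$. There $\Phi$ extends holomorphically across $0$.

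Since $\bar H$ is projective, the map $z\mapsto\alpha(\Phi(t(z)),z)$ therefore extends to a holomorphic map $h\colon\DD'\to\bar H$. It satisfies $h(zg)=g^{-1}h(z)$. At the center of $\DD'$ this gives $g=1$, a contradiction. This proves (ii).

If $G$ is nontrivial, it contains $\mathbb G_a$ or $\mathbb G_m$, and $F$ is uniruled. If $Y$ is a curve, every torsor under a connected linear group over $\CC(Y')$ is trivial, by the theorems of Tsen and Steinberg \cite[Theorem 1.9]{St}. In both cases of (iii), $X\times_YY'$ is thus birational to $F\times Y'$ over $Y'$, and we replace $F$ by a resolution. \qed

\section{Proof of Theorem \ref{thm:klt}}

Let $\lambda$ be the canonical weight of $\Delta$. By Lemma \ref{lem:dec} and Theorem \ref{thm:twisted}(i), we may assume that $J\neq\emptyset$ and that $\sF_m$ is hermitian flat for all $m\in J$. Fix any $m\in J$ and run the argument of \S\ref{sec:proof} with $\sU=\sF_m$.

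Sections of $\sU$ are now rational $m$-canonical forms on the fibers. For a flat unitary frame $(\sigma_\kappa)$, the measure $|\sigma|^{2/m}e^{-\lambda}$ is the volume form $(\sum|\sigma_\kappa|^2)^{1/m}$. Let $\Sigma\subset W$ be the reduced horizontal divisor along which these forms have poles. Shrink $Y^0$ so that $\Sigma$ is flat and $\Sigma_y$ is their reduced polar divisor on $W_y$.

Over a good curve, Proposition \ref{prop:field}(c) says that in the trivializations given by the flow, the density of this measure is killed by $\partial/\partial t$. Being real, it does not depend on $t$. So the flow preserves $\Sigma$, and the mass $\int_{X_t}|\sigma|^{2/m}e^{-\lambda}$ is constant on $C^0$. The proof of (ii) thus applies to the pairs $(W_y,\Sigma_y)$, and it produces a group $G\subset\Aut(F,\Sigma_F)$.

Let $V$ be the space of rational $m$-canonical forms $s$ on $F$ that are regular on $F_{\rm reg}\smallsetminus\Sigma_F$ and satisfy $\int_F|s|^{2/m}<\infty$. It is nonzero because the general fiber of $(X,\Delta)$ is klt. It is finite-dimensional because the poles have order less than $m$. The connected algebraic group $G$ acts on $V$ preserving $\int_F|s|^{2/m}$, so its image is bounded and hence trivial. Thus $G$ preserves the finite measure $|s|^{2/m}$ for any nonzero $s\in V$.

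If $G\neq1$, take $g=1\in\mathbb G_a$ or $g=2\in\mathbb G_m$ in a one-parameter subgroup. For each $x\in F$ the sequence $g^jx$ converges to a fixed point of $g$. By Poincar\'e recurrence $g$ then fixes almost every point, which is impossible. So $G=1$, and $f$ is \'etale-split.

Let $C'\subset Y'$ be the preimage of a good curve. The splitting gives an injective rational map $\sU|_{C'}\dashrightarrow V\otimes\sO_{C'}$. It is bounded, since the mass is constant, and hence regular. A degree zero subsheaf of a trivial bundle is trivial, so the unitary monodromy of $\sU|_{C'}$ is trivial. By the Lefschetz theorem $\pi_1(C)\to\pi_1(Y)$ is onto, so $\sU$ has finite monodromy. \qed

\begin{rmk}
The hypothesis $m\geq2$ is needed: by \cite{CD}, the sheaf $f_*\omega_{X/Y}$ can have a flat summand with infinite monodromy.

The klt hypothesis cannot be weakened to log canonical. Let $f\colon X\to C$ be a non-isotrivial family of curves of genus at least two with a section $\Delta$, and let $m\geq2$. Restriction to $\Delta$ gives a nonzero map $\sF_m\to\sO_C$, while $\sF_m$ contains the ample bundle $f_*\omega_{X/C}^{\otimes m}$. So $\sF_m$ is neither ample nor hermitian flat.
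\end{rmk}

\begin{rmk}
For a general klt twist the monodromy can be infinite, as one sees by pulling back a non-torsion flat line bundle from the base of a product. We do not know whether Theorem \ref{thm:twisted}(iii) holds for arbitrary klt twists when the fibers are uniruled and $\dim Y\geq2$.
\end{rmk}

\end{document}
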